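\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\QED}{\hfill\rule{0.4em}{2ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\head}[1]{\normalsize\bf #1}
\newenvironment{result}[1]{\par\vskip 8pt\noindent{\bf #1}\ \it}{\par\vskip 8pt}
\begin{document}

\begin{center}
{\large\bf COLLISION OF BUBBLES AND LOSS OF UNIQUENESS\\
FOR WAVE MAPS IN 2+1 DIMENSIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Singularities of wave maps in 2+1 dimensions are studied without any symmetry assumption. For the target $S^2$, and hence for compact chiral models and symmetric spaces of compact type, it is proven that any number of harmonic spheres with arbitrary distinct velocities can collide and collapse at a single point, starting from smooth compactly supported data. The data do not determine the outcome: several prescribed configurations of spheres can each emerge from one and the same collision. Consequently, weak solutions that conserve energy and momentum and are smooth except at one point are not unique.
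\end{abstract}

\section{\head{INTRODUCTION}}

Wave maps on 2+1 dimensional Minkowski space are now well understood when the energy is too small for a singularity to form, or when the map is rotationally equivariant. This paper concerns what can happen at a singularity when neither assumption is made. Let $N\subset\R^d$ be a compact Riemannian manifold, isometrically embedded, and let $\Pi(q)$ be the orthogonal projection onto $T_qN$. A wave map $\psi:\R^{2+1}\to N$ is a solution of
\begin{equation}\label{wm}
\cF(\psi):=\Pi(\psi)\Box\psi=D_t\partial_t\psi-D_i\partial_i\psi=0,\qquad \Box=\partial_t^2-\Delta ,
\end{equation}
where $D$ is the Levi-Civita connection pulled back by $\psi$. With $\eta={\rm diag}(-1,1,1)$, its stress-energy tensor is
\begin{equation}
T^{\mu\nu}=\partial^\mu\psi\cdot\partial^\nu\psi-\tfrac12\eta^{\mu\nu}\,\partial^\sigma\psi\cdot\partial_\sigma\psi .
\end{equation}
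Smooth solutions satisfy $\partial_\mu T^{\mu\nu}=0$, so the energy $\int T^{00}dx$ is conserved.

Anco and Isenberg \cite{AI} proved global existence for reductions of (\ref{wm}) under a translation group, allowing also a torsion term. They proposed the unreduced equation, with Lie group and symmetric space targets, as a problem for future work. That equation is now known to have global smooth solutions for small energy \cite{Tao,Tat}, and for all energies below that of the lightest nonconstant harmonic sphere \cite{ST}. Above this threshold singularities form for the target $S^2$ \cite{KST,RS,RR,JLR}. At a singularity a harmonic sphere, possibly Lorentz boosted, shrinks to a point \cite{ST}. In the equivariant case the singular part is a sum of concentric spheres at rest \cite{JL}, and towers of such spheres have been constructed \cite{JK,KP}. Without symmetry, the decomposition theorem of Grinis \cite{G} leaves room for any number of spheres, each with its own velocity; see \cite{DJKM} for a single sphere. To our knowledge no singularity has been exhibited in which two spheres have different velocities.

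A second question is what happens after a singularity. Global weak solutions exist \cite{Sh,MS}, and one whose energy does not increase agrees with the smooth solution while the latter lasts \cite{Str}. A sphere that has collapsed may either be discarded or reappear, as in the harmonic map heat flow \cite{Top,BDH}. For wave maps this can be seen by reflecting in time a solution of \cite{JLR} with time-symmetric radiation. Since (\ref{wm}) is reversible, one might expect the conservation laws to single out a continuation.

We address both questions. For the target $S^2$ the results are as follows.

\medskip\noindent{\bf Collision.}
Any finite number of harmonic spheres of degree $\pm1$, with any distinct subluminal velocities, can collapse at one spacetime point, starting from $C^\infty$ compactly supported data (Theorem~2).

\medskip\noindent{\bf Arbitrary outcome.}
Given an incoming configuration and any finite list of outgoing configurations with no common velocities, there is one set of smooth data whose solution can be continued by every member of the list (Theorems~1 and~3).

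\medskip\noindent{\bf Loss of uniqueness.}
Weak solutions with $\partial_\mu T^{\mu\nu}=0$ are not unique. For solutions that conserve energy, uniqueness is lost exactly at the threshold $4\pi$ (Theorem~4 and Remark~2).

\medskip
The proof uses several known ideas. Approximate solutions of high order go back to \cite{KST}, and solving outward from the singular time goes back to \cite{Me}. Driving the collapse by radiation is taken from \cite{J,JLR,P}, and correcting the energy by a virial term from \cite{RSz,J}. Our alternation of inner and outer corrections is in the spirit of \cite{H,K}. Solitons with different velocities were glued at infinite time, for the scalar critical wave equation, in \cite{MM,K}. The main new ingredient is a free wave with prescribed jets along several timelike rays through one point (Proposition~1). It lets a single radiation field steer all the spheres independently, including spheres that belong to different solutions. The spheres are made to shrink faster than any power of time, which keeps the solutions smooth across the light cone.

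Section~2 defines the configurations and states the main theorem. Approximate solutions are constructed in Section~3 and corrected to exact solutions in Section~4. Section~5 treats continuation through the singularity, and Section~6 contains concluding remarks. The facts needed about the Jacobi operator are proven in the appendix.

\section{\head{BUBBLES AND THEIR COLLISIONS}}

Fix $p\in N$ and write $S^2=\R^2\cup\{\infty\}$. A harmonic map $U:S^2\to N$ is weakly conformal, $\partial_iU\cdot\partial_kU=e\,\delta_{ik}$, and has energy $E(U)=\int e\,dy$. Its Jacobi operator on sections of $U^*TN$ is
\begin{equation}
L\phi=-D_iD_i\phi-{\rm Rm}(\phi,\partial_iU)\partial_iU .
\end{equation}
A {\it Jacobi field} is a solution of $L\phi=0$ that is smooth on $S^2$. We call a nonconstant harmonic map $U$ with $U(\infty)=p$ a {\it bubble} if
\begin{itemize}
\item[(B1)] $\int L\phi\cdot\phi\,dy\ge0$ for all compactly supported sections $\phi$;
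\item[(B2)] the Jacobi fields that vanish at $\infty$ together with their first derivatives are spanned by $\partial_1U$ and $\partial_2U$;
\item[(B3)] $\int y\,e\,dy=0$.
\end{itemize}
Since $e=O(|y|^{-4})$, condition (B3) can always be arranged by a translation.

\medskip\noindent{\bf Remark 1:}
If $N$ is a two-sphere with any metric, every conformal diffeomorphism with $U(\infty)=p$, of either orientation, is a bubble after a translation (Proposition~A). For the unit sphere these are the harmonic maps of degree $\pm1$, and $E(U)=4\pi$. Every symmetric space of compact type, in particular every compact semi-simple Lie group with a bi-invariant metric, contains a totally geodesic immersed round two-sphere \cite{Hel}. Composing with this immersion carries all the solutions below to these targets.

\medskip
A {\it configuration} $\cC$ is a finite set of pairs $(U_j,V_j)$, where the $U_j$ are bubbles and the $V_j\in\R^2$ are distinct velocities with $|V_j|<1$. It is labelled either {\it outgoing} or {\it incoming}. In the outgoing case the $j$th {\it ray} is $x=V_jt$, $t>0$, and its rest coordinates $(\tau_j,\xi_j)$ are obtained from $(t,x)$ by the pure boost with velocity $V_j$. In the incoming case the ray is $x=V_jt$, $t<0$, and the same boost is applied to $(-t,-x)$. In both cases the ray is $\xi_j=0$, $\tau_j>0$. The {\it cone of} $\cC$ is the closed solid light cone, forward or backward, that contains its rays. We put $\gamma_j=(1-|V_j|^2)^{-1/2}$ and
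\begin{equation}\label{defs}
\lambda(\tau)=e^{-(\log\tau)^2},\qquad
q_j=U_j\Big(\frac{\xi_j}{\lambda(\tau_j)}\Big),\qquad
P(\cC)=\sum_jE(U_j)\,\gamma_j\,(1,V_j).
\end{equation}

\begin{result}{Theorem 1.}
Let a finite list of configurations be given, such that no ray belongs to two of them, and let $\varepsilon>0$. There exist $t_0>0$ and a smooth wave map $\psi_*$ on $[-t_0,t_0]\times\R^2$, equal to $p$ outside a compact set and of energy less than $\varepsilon$, with the following property. For each $\cC$ in the list there is a smooth wave map $\psi_\cC$, defined for $0<t\le t_0$ if $\cC$ is outgoing and for $-t_0\le t<0$ if $\cC$ is incoming, such that:
\begin{enumerate}
\item $\psi_\cC=\psi_*$ for $|x|\ge|t|$.
\item For $|x|\le|t|$, the function $\psi_\cC-p-\sum_j(q_j-p)$ and its first derivatives are $O(\lambda(|t|)^{1/3})$.
\item As $t\to0$, $T^{0\nu}[\psi_\cC](t,\cdot)$ converges weakly, as a measure, to $T^{0\nu}[\psi_*](0,\cdot)+P^\nu(\cC)\,\delta_0$.
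\end{enumerate}
\end{result}

The radiation $\psi_*$ is the same for the whole list. Taking a list with one member gives the following result.

\begin{result}{Theorem 2.}
For every nonempty incoming configuration $\cC$ and every $\varepsilon>0$ there are smooth compactly supported data at some time $-t_0$, of energy less than $P^0(\cC)+\varepsilon$, whose solution first becomes singular at $t=0$. It does so only at the origin, where all the bubbles of $\cC$ collide, and it concentrates there exactly the energy-momentum $P(\cC)$.
\end{result}

For the unit sphere, two bubbles with velocities $\pm V$ have $P=(8\pi\gamma,0)$. Hence the invariant mass concentrated at a singular point can take every value above $8\pi$, and is not quantized.

\section{\head{APPROXIMATE SOLUTIONS}}

We add the empty configuration $\emptyset$ to the list and work near the origin of spacetime. Write $X=(t,x)$ and let $R=|X|$ be its Euclidean length. The index $j$ on $\tau_j,\xi_j$ is dropped when only one ray is involved. Put
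\[
\kappa=\lambda'/\lambda=2|\log\tau|/\tau,\qquad \rho=(\lambda(\tau)^2+|\xi|^2)^{1/2}.
\]
As $\tau\to0$ we have $\kappa\tau\to\infty$ and $|\kappa^{(k)}|\le C_k\kappa^{k+1}$. Moreover, for all $c,\epsilon>0$,
\begin{equation}\label{flat}
\tau^{-c}\le C\lambda(\tau)^{-\epsilon},\qquad \lambda(c\tau)\le C\lambda(\tau)^{1-\epsilon}.
\end{equation}
We write $O(\lambda^{a-})$ for a quantity bounded by $C_\epsilon\lambda^{a-\epsilon}$ for every $\epsilon>0$, and $O(\lambda^\infty)$ if this holds for every $a$. By (\ref{flat}), such bounds absorb powers of $R^{-1}$ and $\kappa$, and the argument of $\lambda$ in them may be any quantity comparable to $R$.

Let $K_j(c)=\{|\xi_j|<c\,\delta\tau_j\}$. Here $\delta$ is so small that the cones $K_j(5)$ are disjoint and lie inside the light cone. One more smallness condition on $\delta$, depending only on the velocities, is imposed in Section~4. We call $K_j(1)$ the {\it core} of the ray. Let $\chi$ be a radial cutoff with values in $[0,1]$, equal to 1 on the ball of radius $1/2$ and supported in the unit ball. Put $\chi_j=\chi(\xi_j/2\delta\tau_j)$.

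For a configuration $\cC$, let $\cS(a,b)$ be the space of smooth functions $f$ on some punctured ball about the origin such that, for all $k$ and $\alpha$,
\begin{equation}\label{class}
\begin{aligned}
\partial_\tau^k\partial_\xi^\alpha f&=O(\lambda^{a-})\,\rho^{\,b-|\alpha|}&&\text{in $K_j(4)$, for each ray of $\cC$},\\
\partial_X^\alpha f&=O(\lambda^{a-})&&\text{outside the cores of $\cC$}.
\end{aligned}
\end{equation}
The two conditions are equivalent where both apply. Both indices add under multiplication. Near a ray, $\partial_\tau$ preserves them and $\partial_\xi$ lowers $b$ by one. Since $\lambda\le\rho\le1$,
\begin{equation}
\cS(a,b)\subset\cS(a,b-c)\cap\cS(a-c,b+c)\qquad(c\ge0).
\end{equation}
A family $(f_\cC)$ indexed by the list is called {\it compatible} if $f_\cC=f_\emptyset$ outside the cone of $\cC$, for every nonempty $\cC$.

We first construct the free waves that steer the bubbles. Regard $\xi_j$ as a complex variable, and define five jets along the $j$th ray by
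\[
J_{j,m}u=\partial_{\bar\xi}^{\,m}u\big|_{\xi=0},\qquad J_{j,-m}u=\partial_{\xi}^{\,m}u\big|_{\xi=0}\qquad(m=0,1,2).
\]
They record the value, the spatial gradient and the trace-free spatial Hessian of $u$ as functions of $\tau_j$.

\begin{result}{Proposition 1.}
Let $n$ distinct outgoing rays be given, and let $a>0$. Let $c_{j,m}(\tau)$, $|m|\le2$, be smooth functions with all derivatives $O(\lambda^{a-})$. Then there is a smooth complex solution of $\Box h=0$ near the origin, vanishing in the backward light cone and with all derivatives $O(\lambda^{a-})$, such that $J_{j,m}h=c_{j,m}$ for all $j$ and $m$.
\end{result}

\noindent{\bf Proof:}
Identify $\R^2$ with $\mathbb C$ and write $V_j=2b_j/(1+|b_j|^2)$, where the $b_j$ are distinct points of the unit disc. For $|z|=1$ the Doppler and aberration formulas give
\[
t-{\rm Re}(\bar zx)=\sigma_j\big(\tau_j-{\rm Re}(\bar\zeta_j\xi_j)\big),\qquad
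\sigma_j(z)=\frac{|1-\bar b_jz|^2}{1-|b_j|^2},\quad \zeta_j(z)=\frac{z-b_j}{1-\bar b_jz}.
\]
We look for $h=\sum_{k=1}^{5n}g_k\big(t-{\rm Re}(\bar z_kx)\big)$, with each $g_k$ vanishing for negative arguments. Then
\[
J_{j,m}h=(-\tfrac12\partial_\tau)^{|m|}\sum_k\zeta_j(z_k)^m\,g_k\big(\sigma_j(z_k)\tau\big).
\]
Integrating from $\tau=0$, it suffices to solve
\begin{equation}\label{dil}
\sum_k\zeta_j(z_k)^m\,{\sf D}_{\sigma_j(z_k)}\,g_k=\tilde c_{j,m},\qquad {\sf D}_\sigma g(\tau):=g(\sigma\tau),
\end{equation}
in the class of functions with all derivatives $O(\lambda^{a-})$. By (\ref{flat}) each ${\sf D}_\sigma$ preserves this class. The matrix of (\ref{dil}) has entries in the commutative ring spanned by the ${\sf D}_\sigma$. By Cramer's rule we need only invert its determinant.

On the unit circle we have
\[
\zeta_j^m\sigma_j^{-3}=(1-|b_j|^2)^3\,z^3\,(z-b_j)^{m-3}(1-\bar b_jz)^{-m-3}.
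\]
After division by $z^3$, the only pole of this rational function in the disc is at $b_j$, and it has order $3-m$. These $5n$ functions are therefore linearly independent on the circle. We can thus choose $z_1,\dots,z_{5n}$ so that the matrix $\zeta_j(z_k)^m\sigma_j(z_k)^{-3}$ is invertible. Since ${\sf D}_\sigma\mapsto\sigma^{-3}$ is a ring homomorphism, the determinant of (\ref{dil}) is then nonzero.

Factoring out its largest dilation, we write the determinant as $c\,{\sf D}_{\sigma_0}(1-{\sf K})$. Here $c\ne0$, and ${\sf K}$ is a finite combination of ${\sf D}_\sigma$ with $\sigma\le\theta<1$. Now
\[
|({\sf K}^lg)^{(k)}(\tau)|\le C^l\sup_{(0,\theta^l\tau]}|g^{(k)}|,\qquad
\lambda(\theta^l\tau)\le\lambda(\tau)\,e^{-l^2(\log\theta)^2}.
\]
So $\sum_l{\sf K}^l$ converges on our class and inverts $1-{\sf K}$. The bounds on $h$ follow from those on the $g_k$. \QED

\medskip
The reflection $X\to-X$ gives the same statement for incoming rays. Adding the two waves, we can prescribe the jets on all rays of the list at once.

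\begin{result}{Proposition 2.}
Let $a>0$, and let $f_\cC\in\cS(a,\frac12)$ be a compatible family with values in $\R^d$. Then there is a compatible family $u_\cC\in\cS(a,\frac52)$ with $\Box u_\cC=f_\cC$.
\end{result}

\noindent{\bf Proof:}
Fix $\cC$ and write $f=f_0+\sum_jf_j$, where $f_j=\chi_jf$. The function $f_0$ vanishes on the cores, so it extends smoothly to the origin. Solve $\Box u_0=f_0$ with zero Cauchy data at $t=0$. The value of $u_0$ at $X$ depends only on points with $|X'|\le2|X|$. Hence Duhamel's formula and the equation show that all derivatives of $u_0$ are $O(\lambda^{a-})$.

Let $u_j$ be the solution of $\Box u_j=f_j$ that vanishes for $\tau_j\le0$. It is supported in the cone of $\cC$. By (\ref{class}), each $\partial_\tau^kf_j$ is $O(\lambda^{a-})$ in the H\"older space $C^{1/2}(\R^2_\xi)$. The same holds for $\partial_\tau^ku_j$, because the fundamental solution at time $\tau$ is a positive measure of mass $\tau$. Now
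\begin{equation}\label{ell}
\Delta_\xi\partial_\tau^ku_j=\partial_\tau^{k+2}u_j-\partial_\tau^kf_j .
\end{equation}
The Schauder estimate shows that every $\partial_\tau^ku_j$ is $O(\lambda^{a-})$ in $C^{2,1/2}(\R^2_\xi)$. Repeated use of (\ref{ell}) shows that $u_j$ is smooth for $X\neq0$. Interior estimates on discs of radius comparable to $\tau$ show that all its derivatives are $O(\lambda^{a-})$ outside $K_j(1)$.

The family $\tilde u_\cC=u_0+\sum_ju_j$ solves the equation, and it is compatible by finite speed of propagation. Each ray belongs to exactly one configuration. By Proposition~1 there is therefore a single free wave $h$ with $J_{j,m}h=J_{j,m}\tilde u_\cC$ for every $\cC$ and every ray $j$ of $\cC$. Taking its real part, we may assume $h$ is real. The family $u_\cC=\tilde u_\cC-h$ is still compatible.

On a ray of $\cC$ the five jets of $u=u_\cC$ vanish. There $\partial_\tau^2u=0$, and so $\Delta_\xi u=-f$. The second order Taylor polynomial of $u$ in $\xi$ is thus $-\frac14f(\tau,0)|\xi|^2$. Since $\partial_\tau^kf(\tau,0)=O(\lambda^{a+1/2-})$, the $C^{2,1/2}$ bounds give $\partial_\tau^ku=O(\lambda^{a-})\rho^{5/2}$. Finally, apply the interior gradient estimate for Poisson's equation to $\Delta_\xi\partial_\tau^ku=\partial_\tau^{k+2}u-\partial_\tau^kf$, on discs of radius comparable to $\rho$. Induction on $|\alpha|$, for all $k$ at once, gives (\ref{class}) with $b=\frac52$. \QED

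\medskip
We now set up the nonlinear problem. For a configuration $\cC$ define a map $q$ into $N$ by
\[
q=\begin{cases}
q_j&\text{in }K_j(2),\\
\exp_p\big(\chi(\xi_j/4\delta\tau_j)\exp_p^{-1}q_j\big)&\text{in }K_j(4)\setminus K_j(2),\\
p&\text{elsewhere}.
\end{cases}
\]
Then $q-p\in\cS(1,-1)$. More precisely, in $K_j(2)$,
\begin{equation}\label{qbound}
|\partial_\tau^k\partial_\xi^\alpha(q-p)|\le C\kappa^k\lambda\,\rho^{-1-|\alpha|}.
\end{equation}
Call $v$ {\it tangent} if $\Pi(q)v=v$. For small tangent $v$ put $\psi=\exp_qv$ and
\[
\cP(v)=(d\exp_q)_v^{-1}\,\cF(\psi).
\]
This is again tangent, and it vanishes exactly when $\psi$ is a wave map.

Let $z$ be any linear coordinate. The chain rule, together with the identity $(1-\Pi)\partial_z^2v=2\,\partial_z\Pi\,\partial_zv+(\partial_z^2\Pi)v$ for $\Pi=\Pi(q)$, gives
\begin{equation}\label{Gamma}
\begin{gathered}
(d\exp_q)_v^{-1}D_z\partial_z\psi=D_z\partial_zq+\partial_z^2v+\Gamma_z(v),\\
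\Gamma_z(v)=c_1[\partial_z^2q,v]+c_2[\partial_zq,\partial_zq,v]+c_3[\partial_zq,\partial_zv]+c_4[\partial_zv,\partial_zv].
\end{gathered}
\end{equation}
The $c_i$ are multilinear maps depending smoothly on $(q,v)$. We extend them smoothly to all small $v\in\R^d$.

We also extend the Jacobi operator of each bubble to $\R^d$-valued functions, by letting it act on the normal bundle as the connection Laplacian. Then
\begin{equation}\label{Lext}
L=-(\partial_i+A_i)(\partial_i+A_i)+W\ \ge\ 0
\end{equation}
by (B1). Here $A_i$ is skew, $W$ is symmetric, $\partial^\alpha A_i=O(\langle y\rangle^{-2-|\alpha|})$ and $\partial^\alpha W=O(\langle y\rangle^{-4-|\alpha|})$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. Define $L_\lambda$ by $L_\lambda[\phi(\xi/\lambda)]=\lambda^{-2}(L\phi)(\xi/\lambda)$.

In $K_j(2)$ the map $q(\tau,\cdot)$ is harmonic. The spatial part of $\cP$ therefore vanishes at $v=0$, and its linearization there is $L_\lambda$. So for tangent $v$,
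\begin{equation}\label{P}
\cP(v)=\cF(q)+\cL_0v+\cR(v),\qquad \cL_0=\Box+\sum_j\chi_j(L_\lambda+\Delta_\xi).
\end{equation}
On a core, $\cR(v)$ is the sum of $\Gamma_\tau(v)$ and spatial terms of the forms
\begin{equation}\label{quad}
c[\nabla^2q,v,v],\quad c[\nabla q,\nabla q,v,v],\quad c[\nabla q,v,\nabla v],\quad c[\nabla v,\nabla v],
\end{equation}
with $c$ smooth in $(q,v)$ and $\nabla=\nabla_\xi$. Outside the cores, every term of $\cR(v)$ contains a factor $v$ or $\partial v$. It also contains a second factor that is either of this kind or has all derivatives $O(\lambda^{1-})$. Counting indices, we find for $v\in\cS(\frac12,\frac32)$, $v'\in\cS(a,\frac52)$ and $a\ge\frac12$ that
\begin{equation}\label{Rmap}
\cR(v)\in\cS(1,1),\qquad \cR(v+v')-\cR(v)\in\cS(a+\tfrac12,\tfrac12).
\end{equation}

The first correction is explicit. With $\Lambda U=y^i\partial_iU$ and $D_\Lambda=y^iD_i$ we have, on a core,
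\[
\cF(q)=D_\tau\partial_\tau q=(-\kappa'\Lambda U+\kappa^2D_\Lambda\Lambda U)(\xi/\lambda).
\]
Proposition~A gives solutions of $L\phi_1=\Lambda U$ and $L\phi_2=D_\Lambda\Lambda U$ that grow at most like $|y|^{3/2}$. Using these for each bubble, we set
\begin{equation}\label{v0}
v_0=\sum_j\chi_j\,\lambda^2\,(\kappa'\phi_1-\kappa^2\phi_2)(\xi_j/\lambda)\ \in\ \cS(\tfrac12,\tfrac32).
\end{equation}

\begin{result}{Proposition 3.}
There is a compatible family of tangent fields $v_\cC\in v_0+\cS(\frac12,\frac52)$ such that all derivatives of $\cP(v_\cC)$ are $O(\lambda^\infty)$. Moreover, $\exp_pv_\emptyset$ coincides near the origin with a smooth wave map $\psi_*$, defined for small $|t|$, equal to $p$ outside a compact set, and of energy less than $\varepsilon$.
\end{result}

\noindent{\bf Proof:}

\subsubsection*{Step 1: Initial error}

On the cores $L_\lambda v_0=-\cF(q)$, so $\cP(v_0)=\partial_\tau^2v_0+\cR(v_0)$ there. Outside the cores, $v_0$ and $q-p$ have all derivatives $O(\lambda^{1/2-})$. Hence $\cP(v_0)\in\cS(\frac12,\frac12)$. The family $v_0$ is compatible.

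\subsubsection*{Step 2: Improvement}

Suppose that a compatible family $v\in v_0+\cS(\frac12,\frac52)$ has $f:=-\cP(v)\in\cS(a,\frac12)$, with $a\ge\frac12$. Take $u$ from Proposition~2 and put $v_1=\Pi u\in\cS(a,\frac52)$. Since $\Pi f=f$, (\ref{qbound}) and (\ref{Lext}) give
\[
r:=\cL_0v_1-f=[\Box,\Pi]u+(\cL_0-\Box)v_1\ \in\ \cS(a+1,-\tfrac12)\subset\cS(a+\tfrac14,\tfrac14).
\]
For each ray let $F(\tau,y)=\lambda^2(\chi_j\Pi r)(\tau,\lambda y)$. This is a section of $U_j^*TN$, supported in $|y|\le1/\lambda$, with
\[
\partial_\tau^k\partial_y^\alpha F=O(\lambda^{a+5/2-})\,\langle y\rangle^{1/4-|\alpha|}.
\]
In the notation of the appendix, $\|\partial_\tau^kF\|_{1/4}=O(\lambda^{a+5/2-})$, as the integration costs only a logarithm. Let $G$ be the right inverse of $L$ from Proposition~A. It commutes with $\partial_\tau$, so the interior estimate (\ref{interior}) gives
\[
\partial_\tau^k\partial_y^\alpha GF=O(\lambda^{a+5/2-})\,\langle y\rangle^{9/4-|\alpha|}.
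\]
Therefore
\[
v_2:=-\sum_j\chi_j\,(GF)(\tau_j,\xi_j/\lambda)\ \in\ \cS(a+\tfrac14,\tfrac94)\subset\cS(a,\tfrac52).
\]
On a core we have $L_\lambda v_2=-\Pi r$, and $L_\lambda v_1$ is tangent. Hence
\[
\cL_0(v_1+v_2)-f=(1-\Pi)\partial_\tau^2v_1+\partial_\tau^2v_2 ,
\]
where the first term on the right obeys the bounds of $\cS(a+1,\frac32)$. Outside the cores, $r$ and $v_2$ have all derivatives $O(\lambda^{a+1/4-})$. Together with (\ref{Rmap}) this shows
\[
\cP(v+v_1+v_2)\in\cS(a+\tfrac14,\tfrac12).
\]
The new family is compatible, because $v_2$ is supported in the cone of $\cC$.

\subsubsection*{Step 3: Summation}

Iterating Step~2 gives compatible corrections $v^{(n)}\in\cS(a_n,\frac52)$, with $a_n=\frac12+\frac n4$ and $n\ge0$. Put
\[
v=v_0+\sum_n\chi(X/r_n)\,v^{(n)},
\]
using the same radii $r_n\to0$ for all configurations. Derivatives of the cutoffs are bounded by powers of $R^{-1}$, uniformly in $r_n$. So we can choose $r_n$ so small that the $n$th term satisfies (\ref{class}), for $b=\frac52$ and derivatives of order at most $n$, with $O(\lambda^{a-})$ replaced by $2^{-n}\lambda(R)^{a_n-1/8}$. Then $v-v_0-\sum_{n<k}v^{(n)}\in\cS(a_k,\frac52)$ for every $k$. By (\ref{P}) and (\ref{Rmap}), $\cP(v)\in\cS(a_k,\frac12)$ for every $k$. Since $\rho\ge\lambda$, all derivatives of $\cP(v)$ are $O(\lambda^\infty)$.

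\subsubsection*{Step 4: The radiation}

The field $v_\emptyset$ takes values in $T_pN$. It extends smoothly to the origin and vanishes there to infinite order. Let $\psi_*=\exp_pv_*$ be the local wave map for which $v_*$ has the Cauchy data of $\chi(x/r)v_\emptyset$ at $t=0$. For small $r$ its energy is less than $\varepsilon$.

Near the origin, the difference $v_*-v_\emptyset$ solves a linear wave equation with smooth coefficients and zero Cauchy data. All derivatives of its source are $O(\lambda^\infty)$. Energy estimates in domains of dependence of size comparable to $R$, followed by Sobolev's inequality, show that all derivatives of $v_*-v_\emptyset$ are $O(\lambda^\infty)$. Replacing each $v_\cC$ by $v_\cC+\Pi(q)(v_*-v_\emptyset)$ completes the proof. \QED

\section{\head{EXACT SOLUTIONS}}

We now prove Theorem~1. By the reflection $X\to-X$ it is enough to treat a nonempty outgoing configuration $\cC$. Write $v=v_\cC$. By compatibility, $\exp_qv=\psi_*$ outside the forward light cone, so $\cP(v)$ is supported in that cone. We seek a tangent field $w$, also supported there, with
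\begin{equation}\label{weq}
\cP(v+w)=\cP(v)+\cL w+{\cal N}(w)=0.
\end{equation}
Here $\cL=\cL_0+\cR'(v)$, which acts on all $\R^d$-valued functions, and ${\cal N}$ is at least quadratic in $(w,\partial w)$.

\medskip\noindent{\bf Proof of Theorem 1:}

\subsubsection*{Step 1: Slices adapted to all the rays}

Let $\Theta$ be the mollification of $\max_j(\gamma_j^{-1}+V_j\cdot x)$ by a radial kernel of small support. The graph of the $j$th affine function is the plane $\tau_j=1$. This plane is tangent to the unit hyperboloid on the $j$th ray, and at that point it lies strictly above the other planes. So $\Theta$ agrees with the $j$th affine function near that point. Also $|\nabla\Theta|\le\max_j|V_j|<1$, and $\Theta-x\cdot\nabla\Theta$ lies between two positive constants. The surfaces
\[
\Sigma_s=\{t=s\,\Theta(x/s)\},\qquad s>0,
\]
are therefore uniformly spacelike, and they foliate a neighborhood of the forward cone without its vertex. In the cone $s$ is comparable to $t$. If $\delta$ was chosen small enough, then $s=\tau_j$ in $K_j(4)$.

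From now on $\lambda$ and $\kappa$ are evaluated at $s$, and $s$ is small. We write $\|\cdot\|$ for the norm of $L^2(\Sigma_s)$, and
\[
\|w\|_k=\sum_{|\alpha|\le k}\|\partial_X^\alpha w\|.
\]

\subsubsection*{Step 2: Energy near one bubble}

Work in the rest coordinates of one ray. Let $w$ be an $\R^d$-valued function, compactly supported in $\xi$. Put $Q(w)=\langle L_\lambda w,w\rangle$, which is nonnegative, and
\[
\vartheta=\min(10\kappa\rho,\pi/2),\qquad\omega=\sin\vartheta .
\]
The localization identity
\[
Q(w\sin\vartheta)+Q(w\cos\vartheta)=Q(w)+\big\||\nabla\vartheta|w\big\|^2
\]
gives $Q(\omega w)\le Q(w)+100\kappa^2\|w\|^2$. The rescaled coefficients $A_i$ and $W$ are $O(\rho^{-1})$ and $O(\rho^{-2})$ respectively, while $\omega\le10\kappa\rho$. Hence
\begin{equation}\label{weighted}
\|\omega\nabla w\|\le Q(w)^{1/2}+C\kappa\|w\|.
\end{equation}

Let $Y=\kappa\,\chi(10\kappa\xi)\,\xi$, and let $Z=Y\cdot\nabla+\frac12{\rm div}\,Y$, which is antisymmetric. Since $|Y|\le\vartheta/10\le\omega/6$, (\ref{weighted}) gives $\|Zw\|\le\frac16Q(w)^{1/2}+C\kappa\|w\|$. So for a large constant $C_0$ the quantity
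\begin{equation}
I[w]=\|\partial_\tau w\|^2+Q(w)+2\langle\partial_\tau w,Zw\rangle+C_0\kappa^2\|w\|^2
\end{equation}
is comparable to $\|\partial_\tau w\|^2+Q(w)+\kappa^2\|w\|^2$. It also controls $\|\omega\nabla w\|^2$.

Put $F=\partial_\tau^2w+L_\lambda w$, and let a dot denote $d/d\tau$. Then
\begin{align*}
\dot I={}&2\langle F,\partial_\tau w+Zw\rangle+\big\langle(\dot L_\lambda-[L_\lambda,Z])w,w\big\rangle\\
&+2\langle\partial_\tau w,\dot Zw\rangle+C_0\frac{d}{d\tau}\big(\kappa^2\|w\|^2\big).
\end{align*}
The last two terms are $O(\kappa I)$, because $|\dot Y|\le C\kappa\omega$ and $|{\rm div}\,\dot Y|\le C\kappa^2$. For the second term, scaling gives the exact identity
\[
\dot L_\lambda=[L_\lambda,Z_0]-2\kappa L_\lambda,\qquad Z_0=\kappa(\xi\cdot\nabla+1).
\]
The second term therefore equals $-2\kappa Q(w)+\langle[L_\lambda,Z_0-Z]w,w\rangle$. The vector field $\kappa\xi-Y$ vanishes for $|\xi|\le1/(20\kappa)$, and its derivatives of order $k$ are $O(\kappa|\xi|^{1-k})$. An integration by parts bounds the commutator term by
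\[
C\kappa\int_{|\xi|\ge1/(20\kappa)}\big(|\nabla w|^2+\kappa^2|w|^2\big)d\xi\ \le\ C\kappa I,
\]
since $\omega\ge\sin\frac12$ in this region. We conclude that
\begin{equation}\label{one}
\dot I\le C\kappa I+C\|\partial_\tau^2w+L_\lambda w\|\,I^{1/2}.
\end{equation}

\subsubsection*{Step 3: The linearized equation}

Put $\beta=|v|/\rho+|\nabla v|$ on a core. The field $v_0$ contributes at most $C\kappa^2\lambda^{1/2}\rho^{1/2}$ to $\beta$, and $v-v_0$ contributes at most $C\lambda^{1/4}\rho^{3/2}$. Thus $\beta\le C\min(1,\kappa^2\rho)\le C\kappa\omega$. Also $|\partial_\tau v|\le C$.

Linearizing the terms (\ref{quad}) at $v$ gives first order coefficients $O(\beta)$ and zeroth order coefficients $O(\beta/\rho)$. Treating $\Gamma_\tau$ by (\ref{qbound}), we obtain on a core
\begin{equation}\label{B}
\begin{gathered}
\cL=\partial_\tau^2+L_\lambda+B^0\partial_\tau+B^i\partial_i+B,\\
|B^0|\le C\kappa,\qquad|B^i|\le C\kappa\omega,\qquad|B|\le C\kappa^2 .
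\end{gathered}
\end{equation}
Outside the cores, $\cL-\Box$ is a first order operator with bounded coefficients, and $\omega=1$ because $\kappa s\to\infty$. So (\ref{B}) holds throughout $K_j(2)$.

Let $w$ be smooth and $\R^d$-valued, supported in the cone, and zero for $s$ near 0. Put $w_j=\chi_jw$ and $w_0=w-\sum_jw_j$. Let $I_0$ be $\kappa^2\|w_0\|^2$ plus the usual energy flux of $w_0$ through $\Sigma_s$, for the operator $\Box$ and the multiplier $\partial_t$. It is comparable to $\|\partial w_0\|^2+\kappa^2\|w_0\|^2$ and satisfies
\[
\dot I_0\le C\kappa I_0+C\|\Box w_0\|\,I_0^{1/2}.
\]
The sum ${\cal I}=I_0+\sum_jI[w_j]$ controls $\kappa^2\|w\|^2$, and also the squared $L^2$ norm of $\partial w$ outside the cores. The commutators $[\cL,\chi_j]w$ vanish on the cores and are bounded by $C(\kappa|\partial w|+\kappa^2|w|)$. With (\ref{B}) this gives
\[
\|\Box w_0\|+\sum_j\|(\partial_\tau^2+L_\lambda)w_j\|\le C\|\cL w\|+C\kappa\,{\cal I}^{1/2}.
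\]
By (\ref{one}), $\dot{\cal I}\le C\kappa{\cal I}+C\|\cL w\|\,{\cal I}^{1/2}$. Since $\kappa=(\log\lambda)'$, Gronwall's inequality gives, for some $m_0\ge1$,
\[
{\cal I}(s)^{1/2}\le C\int_0^s\big(\lambda(s)/\lambda(s')\big)^{m_0}\|\cL w(s')\|\,ds'.
\]
As $\omega\ge c\lambda$, we also have $\|w\|_1\le C\lambda^{-1}{\cal I}^{1/2}$. This proves the case $k=0$ of
\begin{equation}\label{lin}
\|w(s)\|_{k+1}\le C_k\int_0^s\lambda(s')^{-m_k}\,\|\cL w(s')\|_k\,ds'.
\end{equation}
For $|\alpha|=k$, the commutator $[\cL,\partial_X^\alpha]$ has order at most $k$, and its coefficients are bounded by a power of $\lambda^{-1}$. Applying the case $k=0$ to $\partial_X^\alpha w$ and using that $\lambda$ is increasing, we obtain (\ref{lin}) for all $k$ by induction.

\subsubsection*{Step 4: The nonlinear equation}

For large $n$, let $w=w^{(n)}$ be the tangent solution of
\[
\cP(v+w)=\chi(ns)\,\cP(v)
\]
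that vanishes for $s\le1/2n$. This is a semilinear wave equation for a section of $q^*TN$. By standard local theory, $w$ exists, is smooth and is supported in the cone, as long as $\|w\|_5$ stays bounded and $|w|$ stays small. It satisfies
\[
\cL w=-(1-\chi(ns))\cP(v)-{\cal N}(w).
\]
All derivatives of the first term on the right are $O(\lambda^\infty)$, uniformly in $n$.

The coefficients of ${\cal N}$ and their derivatives are bounded by powers of $\lambda^{-1}$. In each term of $\partial_X^\alpha{\cal N}(w)$ with $|\alpha|\le k$, at most one factor has more than $k/2+1$ derivatives of $w$. Let $k\ge4$, and suppose $\|w\|_{[k/2]+3}$ is bounded. Then Sobolev's inequality and (\ref{lin}) give, after increasing $m_k$ and for every $M$,
\begin{equation}\label{nonlin}
\|w(s)\|_{k+1}\le C_{k,M}\,\lambda(s)^M+C_k\int_0^s\lambda^{-m_k}\,\|w\|_{[k/2]+3}\,\|w\|_{k+1}\,ds'.
\end{equation}

Take first $k=4$. A bound $\|w\|_5\le\lambda^{m_4+1}$ on $(0,s]$ implies $\|w\|_5\le C\lambda^{m_4+2}$ there. By continuity, $w$ exists and obeys these bounds on an interval $(0,s_0]$ independent of $n$. Each further substitution in (\ref{nonlin}) improves an exponent $M$ to $2M-m_4$. Hence $\|w\|_5=O(\lambda^\infty)$.

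For $k\ge5$ we have $[k/2]+3\le k$. By induction on $k$, the factor $\lambda^{-m_k}\|w\|_{[k/2]+3}$ in (\ref{nonlin}) is bounded, and Gronwall's inequality gives $\|w\|_{k+1}=O(\lambda^\infty)$.

All these bounds are uniform in $n$. A subsequence of the $w^{(n)}$ therefore converges, locally in $C^\infty$, to a solution $w$ of (\ref{weq}). It is supported in the cone, and all its derivatives are $O(\lambda^\infty)$. For small $t_0$ we define $\psi_\cC=\exp_q(v+w)$ for $|x|\le t\le t_0$, and $\psi_\cC=\psi_*$ for $|x|\ge t$. This is a smooth wave map for $0<t\le t_0$, and it has property 1.

\subsubsection*{Step 5: Concentration}

We have $|\partial(\psi_\cC-q)|\le C|\partial(v+w)|+C|v+w|\,|\partial q|$, and $v+w\in\cS(\frac12,\frac32)$. So $\psi_\cC-q$ and its first derivatives are $O(\lambda^{1/2-})$ in the cone. There $q-p-\sum_j(q_j-p)$ and its derivatives are $O(\lambda^{1-})$. This proves property 2.

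Fix $j$ and consider the disc $|x|\le t$ at time $t$. Put $\lambda_j=\lambda(t/\gamma_j)$. On this disc $\partial_\tau q_j$ tends to zero in $L^2$, and so does $\nabla_\xi q_j$ outside the set $|\xi_j|\le\lambda_j^{1/2}$. On that set $\tau_j=t/\gamma_j-V_j\cdot\xi_j$, so $\lambda(\tau_j)/\lambda_j\to1$ uniformly.

By conformality, the stress-energy tensor of the static map $U_j(\xi_j/\lambda_j)$ is $\lambda_j^{-2}e(\xi_j/\lambda_j)\,n^\mu n^\nu$, where $n=\gamma_j(1,V_j)$. Since $d\xi_j=\gamma_j\,dx$, the $j$th bubble contributes $E(U_j)\gamma_j(1,V_j)$ to the limit of $\int T^{0\nu}dx$. The $L^1$ norm of $T^{0\nu}$ on the disc stays bounded. With properties 1 and 2 this proves property 3. \QED

\section{\head{CONTINUATION THROUGH THE SINGULARITY}}

A {\it weak solution} is a map into $N$ with $\partial\psi\in L^\infty_tL^2_x$ that satisfies, in the sense of distributions,
\begin{equation}\label{weak}
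\Box\psi={\rm II}_\psi(\partial_t\psi,\partial_t\psi)-{\rm II}_\psi(\partial_i\psi,\partial_i\psi),
\end{equation}
where II is the second fundamental form of $N$.

\begin{result}{Theorem 3.}
Let $\cC_0$ be an incoming configuration, let $\cC_1,\dots,\cC_r$ be outgoing configurations no two of which share a velocity, and let $\vareps>0$. There are smooth compactly supported data at a time $-t_0$, of energy less than $P^0(\cC_0)+\varepsilon$, and weak solutions $\psi_1,\dots,\psi_r$ on $[-t_0,t_0]\times\R^2$ with these data, such that:
\begin{enumerate}
\item Each $\psi_k$ is smooth except at the origin, and all of them agree outside the forward light cone of the origin.
\item The bubbles of $\cC_0$ collide at the origin, and in $\psi_k$ those of $\cC_k$ emerge from it, in the sense of Theorem~1.
\item $\partial_\mu T^{\mu\nu}[\psi_k]=\big(P^\nu(\cC_k)-P^\nu(\cC_0)\big)\,\delta_{(0,0)}$.
\end{enumerate}
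\end{result}

\noindent{\bf Proof:}
Apply Theorem~1 to the whole list. Let $\psi_k$ equal $\psi_{\cC_0}$ for $t<0$, $\psi_*$ for $t=0$, and $\psi_{\cC_k}$ for $t>0$. Near a point $(0,x)$ with $x\ne0$ it coincides with $\psi_*$. This gives 1 and 2.

The energy is constant on each side of $t=0$, so the right side of (\ref{weak}) is integrable. Multiply a test function by $1-\chi(X/\epsilon)$. The extra term in the weak form of (\ref{weak}) is bounded by
\[
C\epsilon^{-1}\int_{|X|<\epsilon}|\partial\psi_k|\le C\epsilon .
\]
Hence (\ref{weak}) holds across the origin.

Finally, integrate the identity $\partial_\mu T^{\mu\nu}=0$ against a test function over $|t|>\epsilon$, and let $\epsilon\to0$. By property 3 of Theorem~1, the contributions of $\psi_*$ to the two boundary terms cancel. What remains is statement 3. \QED

\begin{result}{Theorem 4.}
Let $N$ be the unit two-sphere, and let $r\ge2$ and $\varepsilon>0$.
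\begin{enumerate}
\item There are smooth compactly supported data of energy less than $4\pi+\varepsilon$ that have $r$ distinct weak solutions with $\partial_\mu T^{\mu0}=0$.
\item There are such data of energy less than $8\pi+\varepsilon$ that have $r$ distinct weak solutions with $\partial_\mu T^{\mu\nu}=0$ for all $\nu$.
\end{enumerate}
Each of these solutions is smooth except at one point, and has its initial energy at every time other than the singular one.
\end{result}

\noindent{\bf Proof:}
Take a small velocity $V\ne0$, and put $V_k=e^{i\pi k/r}V$ for $k=1,\dots,r$. For 1, let $\cC_0$ consist of one bubble with velocity $V$, and $\cC_k$ of one bubble with velocity $V_k$. Then $P^0(\cC_k)=P^0(\cC_0)=4\pi\gamma$. For 2, use two bubbles, with velocities $\pm V$ in $\cC_0$ and $\pm V_k$ in $\cC_k$. Then $P(\cC_k)=P(\cC_0)=(8\pi\gamma,0)$. In both cases Theorem~3 applies. The solutions are distinct because they concentrate on different rays. \QED

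\medskip\noindent{\bf Remark 2:}
The value $4\pi$ is sharp. Smooth compactly supported data of energy below $4\pi$ have a global smooth solution \cite{ST}, and this is the only weak solution whose energy does not increase \cite{Str}.

\medskip\noindent{\bf Remark 3:}
Neither the number of bubbles nor their total degree need be conserved. Two bubbles with velocities $\pm V$ have the same $P$ as $n\ge2$ bubbles with velocities $e^{2\pi ik/n}V'$, provided $2\gamma=n\gamma'$. The degree $\pm1$ of each bubble can be chosen freely. Thus a sufficiently fast head-on collision can produce any number of bubbles while conserving energy and momentum.

\section{\head{CONCLUDING REMARKS}}

These results show that singularities made of several spheres with different velocities, which the decomposition of \cite{G} allows, actually occur for smooth data. They also show that the conservation laws do not select a continuation past a singularity. By Remark~1, both conclusions hold for chiral models on compact semi-simple groups and for symmetric spaces of compact type.

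They also hold for some of the torsion models of \cite{AI}. There the torsion potential may be taken to be $a\wedge b$, where $a$ and $b$ are left-invariant one-forms dual to independent commuting elements of the Lie algebra. If the rank is at least three, both can be chosen to annihilate a root subalgebra $su(2)$. Then $d(a\wedge b)(X_1,X_2,\cdot)=0$ for all $X_1,X_2$ tangent to the corresponding subgroup. Wave maps into that subgroup therefore solve the equation with torsion, for every coupling. We have not treated torsion that acts nontrivially on the bubbles.

The data constructed here are specially prepared, and no stability of the collisions is claimed. Some hypothesis such as (B2) is to be expected, since our radiation $\psi_*$ is smooth, which is impossible for $k$-equivariant blow-up with $k\ge2$ \cite{JYZ}. It remains open which configurations with repeated velocities, or with spheres of higher degree, can occur without symmetry.

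\section*{\head{APPENDIX}}

For a section $f$ of $U^*TN$ over $\R^2$ and $\beta\in\R$, put
\[
\|f\|_\beta^2=\int\langle y\rangle^{-2\beta-2}|f|^2dy .
\]
This notation is used only here and in the proof of Proposition~3. Suppose $L\phi=f$, and let $B$ be the disc of radius $\langle y\rangle/2$ about $y$. Rescaled interior elliptic estimates give
\begin{equation}\label{interior}
\langle y\rangle^{|\alpha|}|\partial^\alpha\phi(y)|\le C\langle y\rangle^{\beta}\|\phi\|_\beta
+C\sum_{|\alpha'|\le|\alpha|}\langle y\rangle^{2+|\alpha'|}\sup_B|\partial^{\alpha'}f| .
\end{equation}

\begin{result}{Proposition A.}
\begin{enumerate}
\item For a bubble $U$ there is a linear map $G$ with $LGf=f$ and $\|Gf\|_{9/4}\le C\|f\|_{1/4}$.
\item For a bubble $U$, the equations $L\phi_1=\Lambda U$ and $L\phi_2=D_\Lambda\Lambda U$ have solutions with $|\partial^\alpha\phi_i|\le C_\alpha\langle y\rangle^{3/2-|\alpha|}$.
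\item If $N$ is a two-sphere, every conformal diffeomorphism $U:S^2\to N$ satisfies (B1) and (B2).
\end{enumerate}
\end{result}

\noindent{\bf Proof of 1:}
In a frame that is smooth near $\infty\in S^2$, the operator $L$ is $-\Delta$ plus terms $O(|y|^{-2})\partial+O(|y|^{-3})$, with corresponding bounds on derivatives. We use the following case of the Fredholm theorem of Lockhart and McOwen \cite{LM}. If $\beta$ is not an integer, such an operator is Fredholm from the space with norm $\sum_{|\alpha|\le2}\|\partial^\alpha\phi\|_{\beta-|\alpha|}$ to the space with norm $\|f\|_{\beta-2}$. As $L$ is symmetric, its range consists of the $f$ that are $L^2$-orthogonal to all solutions of $L\phi=0$ with $\|\phi\|_{-\beta}<\infty$.

Let $\beta>1$. By (\ref{interior}) such a solution is $O(|y|^{-\beta})$. By conformal invariance and removal of the singularity, it is a Jacobi field that vanishes at $\infty$ together with its first derivatives. So by (B2) it equals $c\cdot\nabla U$ for some $c\in\R^2$. For $\beta=3/2$ the range therefore contains every $f$ orthogonal to $\partial_1U$ and $\partial_2U$.

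Next we claim that $dU(\infty)\ne0$. Otherwise the Jacobi field $\Lambda U$ would vanish to second order at $\infty$, and so would equal $c\cdot\nabla U$ for some $c$. By conformality this would force $U$ to be constant. It follows that $|c\cdot\nabla U|$ is comparable to $|c|\,|y|^{-2}$ for large $y$. For $\beta=9/4$ the operator is thus onto, and it has a bounded right inverse $G$.

\medskip\noindent{\bf Proof of 2:}
Both right sides are $O(\langle y\rangle^{-1})$, with corresponding bounds on derivatives. By the case $\beta=3/2$ and (\ref{interior}), it suffices to show that they are orthogonal to $\partial_iU$. Conformality gives $\Lambda U\cdot\partial_iU=y^ie$, whose integral vanishes by (B3). Since $D_\Lambda\partial_iU=D_i\Lambda U-\partial_iU$,
\[
\int D_\Lambda\Lambda U\cdot\partial_iU
=\int\Big(y\cdot\nabla(y^ie)-\tfrac12\partial_i|\Lambda U|^2+y^ie\Big)=-\int y^ie=0 .
\]
There are no boundary terms, because $e=O(|y|^{-4})$.

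\medskip\noindent{\bf Proof of 3:}
Orient $N$ so that $U$ is holomorphic. The energy of a map into $N$ is a homotopy invariant plus a positive multiple of the squared $L^2$ norm of its $\bar\partial$ derivative. So the second variation at $U$ is a positive multiple of $\int|\bar\partial\phi|^2$, which gives (B1). It also shows that the Jacobi fields are the holomorphic sections of $U^*TN\simeq TS^2$. These are the images under $dU$ of the vector fields $(c_0+c_1y+c_2y^2)\partial_y$, with $y$ regarded as a complex variable. Such a field vanishes to second order at $\infty$ only if $c_1=c_2=0$. This is (B2). \QED

\begin{thebibliography}{99}\small
\bibitem{AI} S.~C. Anco and J. Isenberg, Global existence for wave maps with torsion, Comm. Partial Differential Equations 25 (2000).
\bibitem{BDH} M. Bertsch, R. Dal Passo and R. van der Hout, Nonuniqueness for the heat flow of harmonic maps on the disk, Arch. Ration. Mech. Anal. 161 (2002).
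\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, Universality of blow up profile for small blow up solutions to the energy critical wave map equation, Int. Math. Res. Not. (2018).
\bibitem{G} R. Grinis, Quantization of time-like energy for wave maps into spheres, Comm. Math. Phys. 352 (2017).
\bibitem{Hel} S. Helgason, Totally geodesic spheres in compact symmetric spaces, Math. Ann. 165 (1966).
\bibitem{H} P. Hintz, Gluing small black holes along timelike geodesics I: formal solution, preprint.
\bibitem{J} J. Jendrej, Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5, J. Funct. Anal. 272 (2017).
\bibitem{JK} J. Jendrej and J. Krieger, Concentric bubbles concentrating in finite time for the energy critical wave maps equation, preprint (2025).
\bibitem{JL} J. Jendrej and A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, J. Amer. Math. Soc. 38 (2025).
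\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, arXiv:1908.08512.
\bibitem{JYZ} J. Jendrej, Y. Yin and L. Zhao, Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps, arXiv:2607.04952.
\bibitem{K} I. Kadar, Construction of multi-soliton solutions for the energy critical wave equation in dimension 3, preprint (2024).
\bibitem{KP} J. Krieger and J.~M. Palacios, Long finite time bubble trees for two co-rotational wave maps, arXiv:2602.22825.
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, Invent. Math. 171 (2008).
\bibitem{LM} R.~B. Lockhart and R.~C. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{MM} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5, Arch. Ration. Mech. Anal. 222 (2016).
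\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990).
\bibitem{MS} S. M\"uller and M. Struwe, Global existence of wave maps in 1+2 dimensions with finite energy data, Topol. Methods Nonlinear Anal. 7 (1996).
\bibitem{P} M. Pillai, Infinite time blow-up solutions to the energy critical wave maps equation, arXiv:1905.00167.
\bibitem{RR} P. Rapha\"el and I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang-Mills problems, Publ. Math. IH\'ES 115 (2012).
\bibitem{RSz} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011).
\bibitem{RS} I. Rodnianski and J. Sterbenz, On the formation of singularities in the critical $O(3)$ $\sigma$-model, Ann. of Math. 172 (2010).
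\bibitem{Sh} J. Shatah, Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model, Comm. Pure Appl. Math. 41 (1988).
\bibitem{ST} J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension 2+1, Comm. Math. Phys. 298 (2010).
\bibitem{Str} M. Struwe, Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality, Comm. Pure Appl. Math. 52 (1999).
\bibitem{Tao} T. Tao, Global regularity of wave maps II. Small energy in two dimensions, Comm. Math. Phys. 224 (2001).
\bibitem{Tat} D. Tataru, Rough solutions for the wave maps equation, Amer. J. Math. 127 (2005).
\bibitem{Top} P. Topping, Reverse bubbling and nonuniqueness in the harmonic map flow, Int. Math. Res. Not. (2002).
\end{thebibliography}

\end{document}
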